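\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}

\title[Quotient theorems in the polydisc]{The quotient theorems of Nevanlinna and Smirnov fail in the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}
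\subjclass[2020]{Primary 32A35; Secondary 32A22, 32A60, 32U05}

\begin{document}

\begin{abstract}
We construct a function in the Nevanlinna class of the polydisc $\D^n$, $n\geq 2$, which is not a quotient of two functions in the Smirnov class. Almost every level set of this function is a set of uniqueness for the Smirnov class, and in the bidisc this behavior is generic in the sense of Baire. We also construct a meromorphic function of bounded characteristic which is not a quotient of two functions in the Nevanlinna class. In the unit ball, both representations are known to exist, by results of Doubtsov and of Henkin and Skoda. Our obstruction comes from Jensen measures on the torus, whose densities we bound by means of Roth's theorem on arithmetic progressions.
\end{abstract}
\maketitle

\section{Introduction}
Much of the function theory of the unit disc $\D$ rests on the possibility of writing a large function as a quotient of two smaller ones. By the theorems of Nevanlinna and Smirnov, a meromorphic function of bounded characteristic is a quotient of bounded holomorphic functions, and if it is holomorphic, its failure to obey the generalized maximum principle is due to a singular inner factor in the denominator \cite[Chapter~2]{duren}. In several variables, bounded functions are too scarce for this purpose, and one has to ask what should take their place. We show in this paper that the two substitutes which are available in the ball both break down in the polydisc.

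Let $m$ denote normalized Haar measure on the torus $\T^n$, and write $f_r(z)=f(rz)$. A holomorphic function $f$ on $\D^n$ belongs to the \textit{Nevanlinna class} $N(\D^n)$ if
\[
\sup_{0<r<1}\int_{\T^n}\log^+|f_r|\,dm<\infty,
\]
and to the \textit{Smirnov class} $N_*(\D^n)$ if the functions $\log^+|f_r|$ are uniformly integrable \cite[Chapter~3]{rudin}. The second condition says that $\log^+|f|$ has an $n$-harmonic majorant which is quasibounded, that is, the Poisson integral of an $L^1$ function. A meromorphic function $F$ may be written as $f_1/f_0$, where $f_0$ and $f_1$ are holomorphic and have no common hypersurface of zeros, and $F$ has \textit{bounded characteristic} if
\[
\sup_{0<r<1}\int_{\T^n}\log\max(|f_0(r\zeta)|,|f_1(r\zeta)|)\,dm(\zeta)<\infty
\]
(see \cite{stoll} for value distribution on polydiscs). With the sphere in place of the torus, these definitions also make sense in the ball. In either setting, the classical theorems lead to two questions:
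\begin{enumerate}[label=(\Roman*)]
\item Is every function in $N$ a quotient of two functions in $N_*$?
\item Is every meromorphic function of bounded characteristic a quotient of two functions in $N$?
\end{enumerate}

In the ball, both answers are affirmative. Doubtsov \cite{doubtsov} settled (I), even with a zero-free denominator, and (II) follows by applying the theorem of Henkin \cite{henkin} and Skoda \cite{skoda} to the divisor of poles. In the polydisc, Rudin \cite[Section~4.1]{rudin} showed that the zero set of a Hardy space function need not be contained in the zero set of a nontrivial bounded function, and Miles \cite{miles} showed that different Hardy spaces have different zero sets. These examples lie inside the Smirnov class. For $N(\D^n)$ itself, a necessary condition on zero sets is due to Chee \cite{chee} and a sufficient one to Zarantonello \cite{zarantonello}, while the descriptions by Charpentier \cite{charpentier} and Andersson \cite{andersson} concern larger classes of Nevanlinna type. To our knowledge, (I) and (II) have both remained open in the polydisc.

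We answer both questions in the negative, for every $n\geq2$. Call $V\subset\D^n$ a \textit{set of uniqueness} for a class of functions if the only member of the class that vanishes on $V$ is the zero function. Our main result, proved in Section~4, is that there exists $f\in N(\D^n)$ such that
\[
\{f=a\}\text{ is a set of uniqueness for }N_*(\D^n)\text{, for almost every }a\in\C.
\]
Such a function is not a quotient of Smirnov functions, whether or not the denominator is allowed to have zeros, and it follows that $N(\D^n)$ and $N_*(\D^n)$ have different zero sets. In Section~5, we construct a meromorphic function $F$ of bounded characteristic such that
\[
\{F=a\}\text{ is a set of uniqueness for }N(\D^n)\text{, for almost every }a\in\C,
\]
which settles (II).

The first half of the paper prepares the two constructions. Jensen measures are an established tool for recognizing sets of uniqueness (see for instance \cite{khabibullin}), and since our classes are defined by $L^1$ conditions, the relevant ones are those with bounded density. In Section~2, we show that such densities may be multiplied, up to a uniformly small error, when they oscillate on widely separated scales.

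Section~3 contains the step that is particular to the polydisc. We find a plurisubharmonic function $u$, nonnegative on $\T^2$, and a Jensen density $\nu$ such that
\[
\int_{\T^2} u\,dm=1,\qquad u(0)=1-\frac3p,\qquad \int_{\T^2} u\nu\,dm\geq 9,\qquad \|\nu\|_\infty=o(p)
\]
as $p\to\infty$. Thus $u$ almost has the mean value property, and yet $\nu$ detects a large excess. The frequencies involved are placed along a hyperbola, an arrangement familiar from Temlyakov's inequality \cite{temlyakov}, and the bound on $\nu$ comes from Roth's theorem \cite{roth}. The main result is obtained by iterating this example in the manner of a Riesz product.

\section{Jensen densities on the torus}
We work in the bidisc unless otherwise stated. Points of $\C^2$ are multiplied coordinatewise, $m$ denotes normalized Haar measure on any torus, and integrals are taken over $\T^2$ when no domain is indicated. Let $\cO$ be the set of functions holomorphic near $\overline{\D}{}^2$, and let $\cP$ be the set of functions that are plurisubharmonic near $\overline{\D}{}^2$ and not identically $-\infty$ on $\D^2$. We write $v_r(z)=v(rz)$ both for $r\in[0,1]$ and for $r\in[0,1]^2$. For $v\in\cP$, the mean $\int v_r\,dm$ increases with $r_1$ and $r_2$, and it is a finite convex function of $(\log r_1,\log r_2)$ when $r_1,r_2>0$.

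For $\rho\in\{0,1/2\}$ and $v\in\cP$, put
\[
\langle v\rangle_\rho:=\int v_\rho\,dm,\qquad \|v\|_\rho:=2\int v^+\,dm-\langle v\rangle_\rho .
\]
In particular $\langle v\rangle_0=v(0)$. Since $|v_r|=2v_r^+-v_r$, we have
\begin{equation}\label{means}
\int|v_r|\,dm\leq\|v\|_\rho\qquad\text{for }r\in[\rho,1]^2 .
\end{equation}

\begin{definition}
A continuous function $w\geq0$ on $\T^2$ is a \textit{Jensen density} of radius $\rho$, written $w\in\J_\rho$, if
\[
\langle v\rangle_\rho\leq\int vw\,dm\qquad\text{for all }v\in\cP .
\]
\end{definition}
Testing against constants gives $\int w\,dm=1$. The sets $\J_\rho$ are convex and invariant under rotations of $\T^2$, and $1\in\J_{1/2}\subset\J_0$. Averaging the submean value inequality over the discs $\lambda\mapsto\lambda\zeta$, we also see that
\begin{equation}\label{circular}
h(\zeta_1\bar\zeta_2)\in\J_0\qquad\text{whenever } h\in C(\T),\quad h\geq0,\quad \int_\T h\,dm=1 .
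\end{equation}
Distances to $\J_\rho$ will be measured in the supremum norm.

The connection with level sets is given by the following lemma, which uses the classical device of averaging over the value. The radius $1/2$ is there to accommodate functions that vanish at the origin. For $F=f_1/f_0$, we write $\{F=a\}$ for the set where $f_1=af_0$ and $f_0\neq0$.

\begin{lemma}\label{level}
Let $f_0\not\equiv0$ and $f_1$ be holomorphic on $\D^2$, with a discrete set of common zeros, and let $F=f_1/f_0$. Given $w_j\in\J_{1/2}$ and $r_j\in[1/2,1)$, put
\[
T_j:=\int\log\max(|f_0(r_j\zeta)|,|f_1(r_j\zeta)|)\,w_j(\zeta)\,dm(\zeta).
\]
Then, for almost every $a\in\C$, each holomorphic function $g\not\equiv0$ on $\D^2$ that vanishes on $\{F=a\}$ satisfies
\[
\limsup_{j\to\infty}\Big(\int\log^+|g_{r_j}|\,w_j\,dm-T_j\Big)>-\infty .
\]
\end{lemma}
\begin{proof}
Fix $R\geq1$. For $|a|<R$, the quantity
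\[
X_j(a):=\log(1+R)+T_j-\int\log|(f_1-af_0)_{r_j}|\,w_j\,dm
\]
is nonnegative. If $\max(|c_0|,|c_1|)=1$, then either $|c_1-ac_0|\geq1/2$ for all $|a|<R$, or $|c_0|>1/(2R)$. In both cases, the area integral of $\log((1+R)/|c_1-ac_0|)$ over $|a|<R$ is bounded by a constant depending only on $R$. By Fubini's theorem, the same constant bounds the integral of $X_j$, so $\liminf_j X_j(a)<\infty$ almost everywhere by Fatou's lemma.

By Sard's theorem, almost every such $a$ is also a regular value of $F$ on $\{f_0\neq0\}$. If $g\not\equiv0$ vanishes on $\{F=a\}$, then $h:=g/(f_1-af_0)$ is holomorphic outside a discrete set, and hence on all of $\D^2$. As $w_j\in\J_{1/2}$ and $r_j\geq1/2$,
\[
\int\log|h_{r_j}|\,w_j\,dm\geq\int\log|h_{1/4}|\,dm>-\infty .
\]
Thus $\int\log|g_{r_j}|\,w_j\,dm\geq T_j-X_j(a)-K$ with $K$ independent of $j$. Since $R$ was arbitrary, the lemma follows.
\end{proof}

To make use of this, we need a large supply of Jensen densities. We first observe that it suffices to verify the defining inequality approximately.

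\begin{lemma}\label{correction}
Let $w\geq0$ be continuous on $\T^2$, and suppose that
\[
\langle v\rangle_\rho\leq\int vw\,dm+\varepsilon\|v\|_\rho
\]
for all $v\in\cP$ with $\|v\|_\rho<\infty$. Then $\dist(w,\J_\rho)\leq\varepsilon(2+\|w\|_\infty)$.
\end{lemma}
\begin{proof}
Let $\kappa$ range over the weak*-compact convex set $\{0\leq\kappa\leq1\}\subset L^\infty(\T^2)$, let $v$ range over the convex cone $\{v\in\cP:\|v\|_\rho<\infty\}$, and put
\[
\ell(v,\kappa):=\int v(w+2\varepsilon\kappa)\,dm-(1+\varepsilon)\langle v\rangle_\rho .
\]
The hypothesis says that $\max_\kappa \ell(v,\kappa)\geq0$ for every $v$. Since $\ell$ is affine in each variable and continuous in $\kappa$, the minimax theorem \cite{fan} provides a single $\kappa$ such that $\ell(v,\kappa)\geq0$ for all $v$. The function $w':=(w+2\varepsilon\kappa)/(1+\varepsilon)$ therefore satisfies the inequality defining $\J_\rho$, and $|w'-w|\leq\varepsilon(2+\|w\|_\infty)$. If $k$ is a continuous probability density on $\T^2$, then $w'*k\in\J_\rho$, and
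\[
\|w'*k-w\|_\infty\leq\|w'-w\|_\infty+\|w*k-w\|_\infty .
\]
It remains to let $k$ run through an approximate identity.
\end{proof}

\begin{definition}
A sequence of maps
\[
\Phi_j(z)=(z_1z_2)^{d_j}\,(z_1^{N_j},z_2^{M_j}),
\]
with integers $d_j\geq0$ and $N_j,M_j\geq1$, is \textit{admissible} if $(1+d_j)/\min(N_j,M_j)\to0$. We then put $e_j(\omega):=(e^{i\omega_1/N_j},e^{i\omega_2/M_j})$ for $\omega\in\C^2$. A uniformly bounded sequence $b_j\in C(\T^2)$ is \textit{slow} with respect to $(\Phi_j)$ if
\[
\sup_{\zeta\in\T^2}|b_j(\zeta e_j(x))-b_j(\zeta)|\to0,
\]
locally uniformly in $x\in\R^2$.
\end{definition}
Note that a fixed continuous function is always slow. The next result is the multiplication property referred to in the Introduction.

\begin{lemma}\label{transfer}
Let $\nu\in\J_0$, let $(\Phi_j)$ be admissible, and let $a_j,b_j\geq0$ be slow. Then
\[
\dist(a_j+b_j,\J_\rho)\to0\quad\implies\quad\dist\big(a_j+b_j\cdot(\nu\circ\Phi_j),\J_\rho\big)\to0 .
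\]
\end{lemma}
\begin{proof}
Put $c_j:=b_j\cdot(\nu\circ\Phi_j)$ and $K:=\sup_j\|b_j\|_\infty$. Let $v_j\in\cP$ be any sequence with $\|v_j\|_\rho\leq1$, and write
\[
I_j(c,y):=\int v_j(\zeta e_j(iy))\,c(\zeta)\,dm(\zeta),\qquad y\in[0,\infty)^2 .
\]
By Lemma~\ref{correction} and homogeneity, it is enough to prove that
\[
\liminf_{j\to\infty}\big(I_j(a_j+c_j,0)-\langle v_j\rangle_\rho\big)\geq0.
\]
All terms are bounded, by \eqref{means}. We may therefore pass to a subsequence which realizes the lower limit and along which
\[
\langle v_j\rangle_\rho-I_j(a_j,0)\to s,\qquad I_j(c_j,0)\to s' ,
\]
and our task is to show that $s\leq s'$.

We begin with two estimates. Let $\pi_y$ be the product of the harmonic measures of the upper half-plane at $iy_1$ and $iy_2$. Subharmonicity in each variable gives $v_j(\zeta e_j(iy))\leq\int_{\R^2} v_j(\zeta e_j(x))\,d\pi_y(x)$. Hence, for continuous $c\geq0$,
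\begin{equation}\label{poisson}
I_j(c,y)\leq I_j(c,0)+\int_{\R^2}\sup_{\zeta}|c(\zeta e_j(x))-c(\zeta)|\,d\pi_y(x).
\end{equation}
Next, let $(y^j)$ be a bounded sequence in $[0,\infty)^2$, so that $r:=e_j(iy^j)$ tends to $(1,1)$. Then $\langle v_j\rangle_\rho\leq\langle(v_j)_r\rangle_\rho+o(1)$. This is trivial for $\rho=0$, and for $\rho=1/2$ the convexity of the means bounds the difference by $\|v_j\|_\rho\log_2(1/\min(r_1,r_2))$. The hypothesis on $a_j+b_j$, applied to $(v_j)_r$, now gives $\langle v_j\rangle_\rho\leq I_j(a_j+b_j,y^j)+o(1)$. Using \eqref{poisson} for the slow sequence $a_j$, we obtain
\begin{equation}\label{lower}
s\leq I_j(b_j,y^j)+o(1).
\end{equation}

We now rescale. We have $\Phi_j(e_j(\omega))=e^{iA_j\omega}$, where the exponential is taken coordinatewise and the real matrices
\[
A_j=\begin{pmatrix}1+d_j/N_j& d_j/M_j\\ d_j/N_j&1+d_j/M_j\end{pmatrix}
\]
tend to the identity. Let $\Gamma_j$ be the finite kernel of $\Phi_j:\T^2\to\T^2$, and define
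\[
V_j(\omega):=\frac1{\#\Gamma_j}\sum_{\gamma\in\Gamma_j}b_j(\gamma)\,v_j\big(\gamma e_j(A_j^{-1}\omega)\big).
\]
For large $j$, this function is plurisubharmonic near any given compact subset of $\Pi:=\{x+iy: y_1,y_2>0\}$. If $Q$ is any translate of $[0,2\pi)^2$, then $(\gamma,x)\mapsto\gamma e_j(A_j^{-1}x)$ is a bijection from $\Gamma_j\times Q$ onto $\T^2$ which carries normalized product measure to $m$. Together with \eqref{means} and the slowness of $b_j$, this shows that for large $j$, locally uniformly in $y\in(0,\infty)^2$,
\begin{align}
\frac1{|Q|}\int_Q|V_j(x+iy)|\,dx&\leq K,\label{V1}\\
\frac1{|Q|}\int_Q|V_j(x+k+iy)-V_j(x+iy)|\,dx&=o(1),\label{V2}\\
\frac1{|Q|}\int_QV_j(x+iy)\,h(e^{ix})\,dx&=I_j\big(b_j\cdot(h\circ\Phi_j),A_j^{-1}y\big)+o(1),\label{V3}
\end{align}
for each $k\in2\pi\Z^2$ and $h\in C(\T^2)$. In \eqref{V2}, we have used that $e_j(A_j^{-1}k)\in\Gamma_j$, so that translation by $k$ merely replaces the weight $b_j(\gamma)$ by $b_j(\gamma e_j(-A_j^{-1}k))$.

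By \eqref{V1} and the usual compactness theorem for plurisubharmonic functions \cite[Sections~3.2 and~4.1]{hormander}, a subsequence of $(V_j)$ converges in $L^1_{\mathrm{loc}}(\Pi)$ to a plurisubharmonic function. We may assume that $V_j(\cdot+iy)$ also converges in $L^1(Q)$ for almost every $y$. By \eqref{V2}, the limit has the form $V(e^{i\omega})$, where $V$ is plurisubharmonic on $(\D\setminus\{0\})^2$. Moreover, \eqref{V1} and the submean value inequality show that $V(e^{i\omega})$ is bounded from above on $\{y_1,y_2\geq\delta\}$ for each $\delta>0$. Hence $V$ extends plurisubharmonically to $\D^2$.

Taking $h=1$ in \eqref{V3} and using \eqref{lower}, we find that $\int V(e^{-y}\xi)\,dm(\xi)\geq s$ for almost every $y$. Upper semicontinuity then yields $V(0)\geq s$. Since $\nu\in\J_0$, the choice $h=\nu$ and \eqref{poisson} give
\begin{align*}
s\leq\int V(e^{-y}\xi)\,\nu(\xi)\,dm(\xi)&=\lim_{j\to\infty} I_j(c_j,A_j^{-1}y)\\
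&\leq s'+K\int_{\R^2}\sup_\xi|\nu(\xi e^{ix})-\nu(\xi)|\,d\pi_y(x)
\end{align*}
for almost every $y$. The last integral tends to $0$ as $y\to0$, and so $s\leq s'$.
\end{proof}

\section{Plurisubharmonic functions and arithmetic progressions}
Fix an integer $p\geq3$, and let $E:=\{e^{i\theta}:|\theta|\leq\pi/(10p)\}$. The arcs $E$ and $E\cdot E$ have measures $1/(10p)$ and $1/(5p)$. We may therefore choose smooth functions $\alpha,\beta\geq0$ on $\T$, both of mean $1$, such that
\[
\alpha=0\text{ outside }E,\quad \alpha\leq20p,\qquad\qquad \beta=0\text{ on }E\cdot E,\quad\beta\leq1+\frac1p .
\]
Let $q$ be a further integer, which will tend to infinity while $p$, $\alpha$ and $\beta$ stay fixed. For $1\leq k\leq p$ and $\zeta\in\T^2$, put
\[
n_k:=q^k,\qquad m_k:=q^{p+1-k},\qquad\chi_k(\zeta):=\zeta_1^{n_k}\bar\zeta_2^{\,m_k}.
\]
We shall study the function
\begin{equation}\label{udef}
u:=\frac1p\sum_{k=1}^p\alpha(\chi_k),
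\end{equation}
which is nonnegative and has mean $1$ on $\T^2$. Because $n_k$ increases while $m_k$ decreases, $u$ has a plurisubharmonic extension whose value at the origin is close to this mean.

\begin{lemma}\label{extension}
For large $q$, the function $u$ extends to a continuous plurisubharmonic function near $\overline{\D}{}^2$ with $u(0)=1-3/p$.
\end{lemma}
\begin{proof}
Let $H$ be the Poisson integral of $\alpha$, extended to the Riemann sphere by $H(\xi)=H(1/\bar\xi)$. Then $H$ is continuous and nonnegative, and $H(0)=H(\infty)=1$. As $H$ is smooth up to $\T$ from either side, its Laplacian is a measure on $\T$ with bounded density. Hence $H+A\log^+|\xi|$ is subharmonic on $\C$ for some $A>0$, and it follows that
\[
(s,t)\mapsto H(s/t)+A\log\max(|s|,|t|)
\]
is plurisubharmonic on $\C^2$, with value $-\infty$ at the origin. Consequently,
\[
u_1(z):=\frac1p\Big(\sum_{k=1}^pH(z_1^{n_k}/z_2^{m_k})+\mu(z)\Big),\qquad\mu(z):=A\sum_{k=1}^p\log\max(|z_1|^{n_k},|z_2|^{m_k}),
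\]
is plurisubharmonic on $\C^2$ and agrees with \eqref{udef} on $\T^2$.

Consider a point $z\in\overline{\D}{}^2$ with $\mu(z)=-1$. All terms of $\mu(z)$ are nonpositive, so
\[
\max(|z_1|^{n_l},|z_2|^{m_l})\geq e^{-1/A}\ \text{ for all }l,\qquad\max(|z_1|^{n_k},|z_2|^{m_k})\leq e^{-1/(pA)}\ \text{ for some }k.
\]
For $l>k$ we have $|z_1|^{n_l}\leq e^{-q/(pA)}$, and for $l<k$ we have $|z_2|^{m_l}\leq e^{-q/(pA)}$. Thus, when $l\neq k$, the ratio $z_1^{n_l}/z_2^{m_l}$ is close to $0$ or to $\infty$, and $H(z_1^{n_l}/z_2^{m_l})=1+o(1)$ as $q\to\infty$, uniformly in $z$. The term with $l=k$ is nonnegative. For large $q$, we conclude that
\[
u_1>1-\frac3p\quad\text{on }\{\mu=-1\}\cap\overline{\D}{}^2 .
\]
By continuity, this inequality persists on the part of $\{\mu=-1\}$ that lies in a slightly larger bidisc. On that bidisc, the function
\[
u:=\begin{cases}u_1,&\mu\geq-1,\\ \max(u_1,1-3/p),&\mu<-1,\end{cases}
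\]
coincides with $u_1$ near $\{\mu=-1\}$, and is therefore continuous and plurisubharmonic. It has the required values on $\T^2$ and at the origin.
\end{proof}

The function $u$ is itself a Jensen density, but its supremum is of order $p$, which is just too large for our purposes. We shall modify its terms so that only a few of them can be nonzero at any one point. Let $r_3(p)$ be the largest cardinality of a subset of $\{1,\dots,p\}$ containing no three distinct numbers in arithmetic progression. Roth's theorem \cite{roth} states that $r_3(p)/p\to0$ as $p\to\infty$.

\begin{lemma}\label{density}
For large $q$, there exists $\nu\in\J_0$ with $\nu\leq41\,r_3(p)$ and $\int u\nu\,dm\geq9$.
\end{lemma}
\begin{proof}
Define
\[
W_k:=\alpha(\chi_k)\prod_{l=1}^{\min(k-1,p-k)}\beta(\chi_{k-l}\chi_{k+l}),\qquad W:=\frac1p\sum_{k=1}^pW_k ,
\]
and note that $W_k\leq20p(1+1/p)^{p/2}\leq40p$. If $W_{k-l}$ and $W_{k+l}$ are both nonzero at some point, with $l\geq1$, then $\chi_{k-l}$ and $\chi_{k+l}$ lie in $E$ there. In that case $\beta(\chi_{k-l}\chi_{k+l})=0$, and so $W_k=0$. Hence the set $\{k:W_k(\zeta)\neq0\}$ never contains a three-term progression, and
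\[
W\leq40\,r_3(p).
\]

We next show that $\dist(W_k,\J_0)\to0$ as $q\to\infty$, by introducing the factors of $W_k$ one at a time. Each step is an application of Lemma~\ref{transfer}, with $q$ as the index, with $a_q=0$, and with a density of the form \eqref{circular}. For the first factor $\alpha(\chi_k)$, we take $b_q=1$ and $\Phi_q(z)=(z_1^{n_k},z_2^{m_k})$. For the factor $\beta(\chi_{k-l}\chi_{k+l})$, we take
\[
\Phi_q(z)=\big(z_1^{n_{k-l}+n_{k+l}},z_2^{m_{k-l}+m_{k+l}}\big),
\]
and let $b_q$ be the product of the preceding factors. This product is a fixed continuous function of the characters $\chi_i$ with $|i-k|<l$. For these indices, $n_i\leq n_{k+l}/q$ and $m_i\leq m_{k-l}/q$, so $b_q$ is slow, as required. By convexity, it follows that $\dist(W,\J_0)\to0$.

Finally, $(\chi_1,\dots,\chi_p)$ becomes equidistributed in $\T^p$ as $q\to\infty$, since any fixed nontrivial integer combination of $q,\dots,q^p$ is eventually nonzero. The factors of $W_k$ involve disjoint sets of characters, and therefore
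\[
\int uW\,dm\geq\frac1{p^2}\sum_{k=1}^p\int\alpha(\chi_k)W_k\,dm\longrightarrow\frac1p\int_\T\alpha^2\,dm\geq\frac1{p\,m(E)}=10 .
\]
For large $q$, any $\nu\in\J_0$ with $\|\nu-W\|_\infty\leq1/2$ has the stated properties.
\end{proof}

The following proposition summarizes what we need from this section.

\begin{proposition}\label{block}
For every $\delta>0$, there exist numbers $B\geq2$ and $L>0$, a continuous function $U\geq0$ on $\T^2$, a function $P\in\cO$ and a density $\nu\in\J_0$ such that
\begin{equation}\label{PU}
P(0)=1,\qquad\log|P|\leq L(U-1)\ \text{ on }\T^2,
\end{equation}
and
\begin{equation}\label{Unu}
\int U\,dm\leq1+\frac\delta B,\qquad\nu\leq B,\qquad\int U\nu\,dm\geq9 .
\end{equation}
\end{proposition}
\begin{proof}
By Roth's theorem, we may choose $p$ so that $B:=41\,r_3(p)$ satisfies $4/p\leq\delta/B$. Fix $q$ large enough for both lemmas, and put $U:=u+4/p$. Then \eqref{Unu} holds.

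To find $P$, we argue as in Demailly's approximation theorem \cite{demailly}. Let $\Omega\supset\overline{\D}{}^2$ be a bidisc on which $u$ is continuous and plurisubharmonic. By the Ohsawa--Takegoshi theorem \cite{ot} for extension from a point, there is a constant $c$ such that, for every $L>0$, some holomorphic function $P$ on $\Omega$ satisfies
\[
P(0)=1,\qquad\int_\Omega|P|^2e^{-2L(u-u(0))}\,dV\leq c .
\]
Apply the submean value inequality to $|P|^2$ on balls centered on $\T^2$, of a fixed radius so small that $u$ oscillates by at most $1/(2p)$ on each of them. For large $L$, this gives $\log|P|\leq L(u-u(0)+1/p)=L(U-1)$ on $\T^2$.
\end{proof}

\section{Quotients of Smirnov functions}
Suppose that $\varphi\geq0$ majorizes $\log|f|$ on the torus. We want to multiply $f$ by a function that is close to $1$ on a large compact set, in such a way that $\varphi$ is essentially replaced by $\varphi$ times a rapidly oscillating copy of $U$. The difficulty is that we have no control over $L$ and cannot take roots of $P$. We get around it by first concentrating $\varphi$ into spikes of height $L$, using Rudin's device of shifting spectra by a high power of a monomial \cite[Section~2.4]{rudin}.

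\begin{lemma}\label{step}
Let $U,\varphi\geq0$ be continuous on $\T^2$, and let $P\in\cO$ and $L>0$ satisfy \eqref{PU}. Then there exist an admissible sequence $(\Phi_j)$, functions $G_j\in\cO$ and continuous functions $\psi_j\geq0$ on $\T^2$ such that
\begin{enumerate}[label=(\roman*)]
\item $G_j(0)=1$, and $G_j\to1$ locally uniformly on $\D^2$;
\item $\varphi+\log|G_j|\leq\psi_j$ on $\T^2$;
\item for every $h\in C(\T^2\times\T^2)$,
\[
\int\psi_j(\zeta)\,h(\zeta,\Phi_j(\zeta))\,dm(\zeta)\to\iint\varphi(\zeta)U(\xi)\,h(\zeta,\xi)\,dm(\zeta)\,dm(\xi).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Replacing $(P,L)$ by $(P^k,kL)$ for a large integer $k$, we may assume that $\varphi\leq L$. The function
\[
\eta(t):=\max_{\xi\in\T^2}\big(\log|P(t\xi)|-Lt(U(\xi)-1)\big)^+
\]
is continuous on $[0,1]$, and $\eta(0)=\eta(1)=0$ by \eqref{PU}. Let $\tau(\zeta,\lambda)=\sum_k\tau_k(\zeta)\lambda^k$ be a Fej\'er mean of the indicator function of
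\[
\{(\zeta,e^{2\pi it}):0\leq t\leq\varphi(\zeta)/L\}\subset\T^2\times\T .
\]
This is a trigonometric polynomial with values in $[0,1]$, and as its order tends to infinity,
\begin{equation}\label{fejer}
\int|\varphi-L\tau_0|\,dm\to0,\qquad\int_{\T^3}\eta(\tau)\,dm\to0 .
\end{equation}

We regard trigonometric polynomials as Laurent polynomials, and put
\[
b(z):=\tau\big(z,(z_1z_2)^D\big),\qquad Y(z):=2\sum_{k\geq1}\tau_k(z)(z_1z_2)^{kD}.
\]
On $\T^2$ we have $b=\tau_0+\operatorname{Re}Y$. For large integers $D$, the function $Y$ is a polynomial with $Y(0)=0$, and $Y\to0$ locally uniformly on $\D^2$ as $D\to\infty$. Given $D$, choose $d\geq0$ so that $(z_1z_2)^db(z)$ is a polynomial, and let $\Phi(z):=(z_1z_2)^d(z_1^N,z_2^N)$. By the maximum principle, $b\Phi$ is a polynomial map of $\overline{\D}{}^2$ into itself. It fixes the origin, and tends to $0$ locally uniformly on $\D^2$ as $N\to\infty$. Now define
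\[
G:=e^{LY}\,P(b\Phi),\qquad\psi:=Lb\cdot(U\circ\Phi)+\eta(b)+|\varphi-L\tau_0| .
\]
Then $G\in\cO$ and $G(0)=1$, and on $\T^2$ we have
\[
\varphi+\log|G|\leq\varphi+L(b-\tau_0)+Lb\,(U\circ\Phi-1)+\eta(b)\leq\psi .
\]

Let first $N$, then $D$, and finally the order of $\tau$ tend to infinity. In the first limit, $(\zeta,\Phi(\zeta))$ becomes equidistributed in $\T^4$, and in the second, $(\zeta,(\zeta_1\zeta_2)^D)$ becomes equidistributed in $\T^3$. In view of \eqref{fejer}, the convergence statements in (i) and (iii) hold for this iterated limit. Since $C(\T^4)$ is separable, they also hold along a diagonal sequence, which we may choose so that $(1+d)/N\to0$.
\end{proof}

Each application of this lemma increases the integral of $\varphi$ by a factor of about $1+\delta/B$. We shall see that a number of applications proportional to $B$ is enough to move almost all of the mass to the peaks of a Jensen density. The total increase is then small with $\delta$.

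\begin{proposition}\label{cascade}
Let $\varphi\geq0$ be continuous on $\T^2$ with $\varphi\not\equiv0$, let $C>1$ and $0<\varepsilon<1$, and let $K\subset\D^2$ be compact. Then there exist $G\in\cO$, a continuous function $\psi\geq0$ on $\T^2$ and $w\in\J_{1/2}$ such that
\[
G(0)=1,\qquad|G-1|<\varepsilon\text{ on }K,\qquad\varphi+\log|G|\leq\psi\text{ on }\T^2,\qquad w\leq C,
\]
and
\[
\int\psi\,dm\leq(1+\varepsilon)\int\varphi\,dm,\qquad\int\psi w\,dm\geq(1-\varepsilon)\,C\int\varphi\,dm .
\]
\end{proposition}
\begin{proof}
Put $s:=\log(C/\varepsilon)$, choose $0<\delta\leq1/2$ with $e^{2\delta(s+1)}\leq1+\varepsilon$, and let $B,L,U,P,\nu$ be given by Proposition~\ref{block}. For $0<x<C$ and $0\leq y\leq B$, define
\[
\theta:=\frac1B\Big(1-\frac xC\Big)(y-1),\qquad S(x,y):=x(1+\theta),\qquad\Lambda(x):=\frac Cx-1 .
\]
Then $-1/2\leq\theta\leq1-x/C$, so that $0<S(x,y)<C$. We have $(1+\theta)^{-1}\leq1-\theta/2$ when $y\geq1$, and $(1+\theta)^{-1}\leq1-2\theta$ when $y\leq1$. In both cases,
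\[
\Lambda(S(x,y))\leq\Lambda(x)\Big(1+\frac{2-y/2}B\Big).
\]
It follows from \eqref{Unu} that
\begin{equation}\label{contract}
\int U\,\Lambda(S(x,\nu))\,dm\leq\Lambda(x)\Big(\Big(1+\frac\delta B\Big)\Big(1+\frac2B\Big)-\frac9{2B}\Big)\leq\Lambda(x)\Big(1-\frac3{2B}\Big).
\end{equation}

Starting from $\varphi_0:=\varphi$ and $w_0:=1$, we shall construct continuous functions $\varphi_t\geq0$, densities $w_t\in\J_{1/2}$ with $0<w_t<C$, and functions $g_t\in\cO$ with $g_t(0)=1$, as close to $1$ on $K$ as we wish, such that $\varphi_t+\log|g_t|\leq\varphi_{t+1}$ on $\T^2$ and
\begin{equation}\label{induction}
\begin{aligned}
\int\varphi_{t+1}\,dm&\leq\Big(1+\frac{2\delta}B\Big)\int\varphi_t\,dm,\\
\int\varphi_{t+1}\Lambda(w_{t+1})\,dm&\leq\Big(1-\frac1B\Big)\int\varphi_t\Lambda(w_t)\,dm .
\end{aligned}
\end{equation}
Since $\int\log|g_t|\,dm\geq0$, the integrals $\int\varphi_t\,dm$ will be nondecreasing in $t$, and in particular positive.

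Suppose that $\varphi_t$ and $w_t$ are given, and apply Lemma~\ref{step} to $\varphi_t$ to obtain $\Phi_j$, $G_j$ and $\psi_j$. With $b:=w_t(1-w_t/C)/B$ and $a:=w_t-b$, we have $a,b\geq0$ and
\[
S(w_t,\nu\circ\Phi_j)=a+b\cdot(\nu\circ\Phi_j).
\]
By Lemma~\ref{transfer}, there exist $\tilde w_j\in\J_{1/2}$ with $\|\tilde w_j-S(w_t,\nu\circ\Phi_j)\|_\infty\to0$. For large $j$, the values of $\tilde w_j$ lie in a fixed compact subset of $(0,C)$. Hence Lemma~\ref{step}(iii) gives
\begin{align*}
\int\psi_j\,dm&\to\int U\,dm\int\varphi_t\,dm,\\
\int\psi_j\Lambda(\tilde w_j)\,dm&\to\iint\varphi_t(\zeta)U(\xi)\,\Lambda\big(S(w_t(\zeta),\nu(\xi))\big)\,dm(\zeta)\,dm(\xi).
\end{align*}
By \eqref{Unu} and \eqref{contract}, these limits are strictly smaller than the right-hand sides of \eqref{induction}. We may thus take $(\varphi_{t+1},w_{t+1},g_t):=(\psi_j,\tilde w_j,G_j)$ for a large $j$.

We stop at $T:=\lceil Bs\rceil$, and put $G:=g_0\cdots g_{T-1}$, $\psi:=\varphi_T$ and $w:=w_T$. As $T$ is known in advance, we can arrange that $|G-1|<\varepsilon$ on $K$. By construction, $\varphi+\log|G|\leq\psi$, and \eqref{induction} yields
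\[
\int\psi\,dm\leq e^{2\delta(s+1)}\int\varphi\,dm,\qquad\int\psi\Lambda(w)\,dm\leq Ce^{-s}\int\varphi\,dm=\varepsilon\int\varphi\,dm .
\]
The last assertion now follows from $w/C\geq1-\Lambda(w)$ and $\int\psi\,dm\geq\int\varphi\,dm$.
\end{proof}

Let $X$ be the set of holomorphic functions $f$ on $\D^2$ with $\int\log^+|f_r|\,dm\leq1$ for all $r<1$, equipped with the topology of locally uniform convergence. It is a closed subset of a Fr\'echet space, so Baire's theorem applies to it.

\begin{theorem}\label{main}
There is a dense $G_\delta$ subset of $X$ all of whose members $f$ have the following property: for almost every $a\in\C$, the set $\{f=a\}$ is a set of uniqueness for $N_*(\D^2)$.
\end{theorem}
\begin{proof}
We shall use the fact that if $h\geq0$ is integrable and $w\leq C$ is a probability density, then
\begin{equation}\label{ui}
\int hw\,dm\leq\lambda+C\int(h-\lambda)^+\,dm\qquad\text{for all }\lambda>0 .
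\end{equation}
In particular, the left-hand side is $o(C)$ as $C\to\infty$, uniformly in $w$ and uniformly for $h$ in a uniformly integrable family.

Let $O_j$ be the set of $f\in X$ for which there exist $r\in[1/2,1)$, $C\geq j$ and $w\in\J_{1/2}$ such that
\[
w\leq C\quad\text{and}\quad\int\log^+|f_r|\,w\,dm>\frac C2 .
\]
This set is open in $X$, and we claim that it is dense.

We first check that the functions $f\in\cO$ with $3/4<\int\log^+|f|\,dm<1$ are dense in $X$. Any nonzero $f\in X$ is a limit of the functions $rf_r$, and $0$ is a limit of small constants. It therefore suffices to approximate a nonzero $f\in\cO$ with $\int\log^+|f|\,dm\leq3/4$. Choose $t_0>0$ so that the mean of $\log^+|f(\zeta)e^{t_0\lambda}|$ over $(\zeta,\lambda)\in\T^3$ exceeds $1$. By equidistribution and the intermediate value theorem, for each large integer $D$ there exists $t\in[0,t_0]$ such that
\[
\int\log^+\big|f(\zeta)\exp(t\zeta_1^D)\big|\,dm(\zeta)=\frac78 .
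\]
The functions $f\exp(tz_1^D)$ tend to $f$ as $D\to\infty$, as required.

Now fix $f\in\cO$ such that $\varphi:=\log^+|f|$ satisfies $3/4<\int\varphi\,dm<1$. Let $K\subset\D^2$ be compact, and let $0<\varepsilon<1/12$ be so small that $(1+\varepsilon)\int\varphi\,dm\leq1$. The function $\log^-|f|:=\varphi-\log|f|$ is integrable on $\T^2$, so by \eqref{ui} we may fix $C>j$ such that $\int\log^-|f|\,w\,dm\leq C/8$ for all probability densities $w\leq C$. Let $G$, $\psi$ and $w$ be given by Proposition~\ref{cascade}. Then $\log^+|fG|\leq\psi$ on $\T^2$, and hence $fG\in X$. The nonnegative function $\psi-\varphi-\log|G|$ has integral at most $\varepsilon\int\varphi\,dm$, because $G(0)=1$. Therefore
\begin{align*}
\int\log^+|fG|\,w\,dm&\geq\int\psi w\,dm-\int(\psi-\varphi-\log|G|)\,w\,dm-\int\log^-|f|\,w\,dm\\
&\geq(1-2\varepsilon)\,C\int\varphi\,dm-\frac C8>\frac C2 .
\end{align*}
By continuity, the same holds for $(fG)_r$ with $r$ close to $1$. Thus $fG\in O_j$, and since $K$ and $\varepsilon$ were arbitrary, $O_j$ is dense.

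Finally, let $f\in\bigcap_jO_j$, with corresponding $r_j$, $C_j$ and $w_j$. We apply Lemma~\ref{level} with $f_0=1$ and $f_1=f$, so that $T_j>C_j/2$. For every $g\in N_*(\D^2)$, we have $\int\log^+|g_{r_j}|\,w_j\,dm=o(C_j)$ by \eqref{ui}, and hence
\[
\int\log^+|g_{r_j}|\,w_j\,dm-T_j\to-\infty .
\]
For almost every $a$, the lemma shows that no such $g\not\equiv0$ vanishes on $\{f=a\}$.
\end{proof}

\begin{corollary}\label{smirnov}
For every $n\geq2$, there exists $f\in N(\D^n)$ such that $\{f=a\}$ is a set of uniqueness for $N_*(\D^n)$ for almost every $a\in\C$. This function is not a quotient of two functions in $N_*(\D^n)$.
\end{corollary}
\begin{proof}
Take $f$ from Theorem~\ref{main}, and regard it as a function on $\D^n$. If $n\geq3$, $g$ is holomorphic on $\D^n$ and $z'\in\D^{n-2}$, then the Poisson inequality gives a constant $c(z')$ such that
\[
\log^+|g(r\zeta,z')|\leq c(z')\int_{\T^{n-2}}\log^+|g(r\zeta,r\zeta')|\,dm(\zeta')
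\]
for $\zeta\in\T^2$ and $r$ close to $1$. Hence the slices $g(\cdot,z')$ of a function in $N_*(\D^n)$ belong to $N_*(\D^2)$, and likewise for $N$. The first assertion follows. If $f=g/h$ with $g,h\in N_*(\D^n)$, then $g-ah\in N_*(\D^n)$ vanishes on $\{f=a\}$. Thus $g=ah$ for almost every $a$, which forces $h\equiv0$.
\end{proof}

\begin{remark}
The obstruction is of a potential-theoretic nature. In the disc, a positive harmonic function is the sum of a quasibounded and a singular part \cite{parreau}, and the singular part of a majorant of $\log^+|f|$ supplies the denominator in Smirnov's theorem. For $f\in\bigcap_jO_j$, there is not even an inequality
\[
\log^+|f|\leq h+v\quad\text{on }\D^2
\]
in which $h\geq0$ is the Poisson integral of an $L^1$ function and $v\not\equiv+\infty$ is plurisuperharmonic. Indeed, $\int h_{r_j}w_j\,dm=o(C_j)$ by \eqref{ui}, while $\int v_{r_j}w_j\,dm\leq\int v_{1/4}\,dm<\infty$.
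\end{remark}

\section{Meromorphic functions of bounded characteristic}
For question (II), the denominator is not required to have a controlled majorant, and no iteration is needed. Each of its factors comes from a single application of Lemma~\ref{step}.

\begin{lemma}\label{factor}
For every integer $k\geq1$, there exist $G\in\cO$, $w\in\J_{1/2}$ and $r\in[1/2,1)$ such that $G(0)=1$, $|G-1|<2^{-k}$ on $(1-2^{-k})\overline{\D}{}^2$, and
\[
\int\log|G|\,dm<2^{-k},\qquad\int\log|G_r|\,w\,dm>k\|w\|_\infty .
\]
\end{lemma}
\begin{proof}
Apply Proposition~\ref{block} with $\delta=2^{-k-1}/k$, and then Lemma~\ref{step} with the constant function $\varphi=kB$. By Lemma~\ref{transfer} with $a_j=0$ and $b_j=1$, there exist $w_j\in\J_{1/2}$ such that $\|w_j-\nu\circ\Phi_j\|_\infty\to0$. From Lemma~\ref{step}(iii) and \eqref{Unu}, we see that for large $j$,
\[
w_j\leq2B,\qquad\int(\psi_j-kB)\,dm<2^{-k},\qquad\int(\psi_j-kB)\,w_j\,dm>7kB .
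\]
Since $\log|G_j|\leq\psi_j-kB$ and $\int\log|G_j|\,dm\geq0$, both $\log|G_j|$ and the nonnegative function $\psi_j-kB-\log|G_j|$ have integral less than $2^{-k}$. Consequently,
\[
\int\log|G_j|\,w_j\,dm>7kB-B>k\|w_j\|_\infty .
\]
Take $G:=G_j$ and $w:=w_j$ with $j$ large. As $r\to1$, the functions $\log|G_r|$ are uniformly bounded from above and converge to $\log|G|$ almost everywhere on $\T^2$, and their means converge as well. They therefore converge in $L^1(\T^2)$, so any $r$ close to $1$ will do.
\end{proof}

\begin{theorem}\label{nevanlinna}
For every $n\geq2$, there exists a meromorphic function $F$ of bounded characteristic on $\D^n$ such that $\{F=a\}$ is a set of uniqueness for $N(\D^n)$ for almost every $a\in\C$. This function is not a quotient of two functions in $N(\D^n)$.
\end{theorem}
\begin{proof}
By the argument of Corollary~\ref{smirnov}, it is enough to prove the first assertion for $n=2$. Let $G_k$, $w_k$ and $r_k$ be given by Lemma~\ref{factor}.

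We may assume that no two of the functions $G_k$ vanish on a common curve in $\D^2$. To arrange this inductively, pick a point $z$ on each of the countably many irreducible components of the zero set of $G_1\cdots G_{k-1}$. Since $G_k(0)=1$, each function $\lambda\mapsto G_k(\lambda z)$ has only finitely many zeros on $\T$. Choose $\lambda\in\T$ avoiding all of these zeros, and replace $G_k$ and $w_k$ by $G_k(\lambda\,\cdot)$ and $w_k(\lambda\,\cdot)$. The conclusions of Lemma~\ref{factor} are unaffected.

By monotone convergence, there exist $0<\delta_k<1/2$ with $\int\log\max(|G_k|,\delta_k)\,dm<2^{-k}$. Define
\[
f_0:=\prod_{k=1}^\infty G_k,\qquad f_1:=\sum_{k=1}^\infty2^{-k}\delta_k\prod_{l\neq k}G_l,\qquad F:=\frac{f_1}{f_0}=\sum_{k=1}^\infty\frac{2^{-k}\delta_k}{G_k}.
\]
The products and the series defining $f_0$ and $f_1$ converge locally uniformly on $\D^2$. At a zero of $G_k$, the function $f_1$ vanishes only if some other $G_l$ does. As only finitely many of the $G_k$ have zeros in a given compact set, the common zeros of $f_0$ and $f_1$ form a discrete set. Furthermore, $|F|\leq\sup_k\delta_k/|G_k|$ wherever $f_0\neq0$, and hence
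\[
\log\max(|f_0|,|f_1|)\leq\sum_{k=1}^\infty\log\max(|G_k|,\delta_k).
\]
This series converges locally uniformly, and its $k$th term has mean less than $2^{-k}$ over every torus $r\T^2$. Thus $F$ has bounded characteristic.

Finally, $f_0/G_k$ is holomorphic with value $1$ at the origin, and $w_k\in\J_0$. The numbers $T_k$ of Lemma~\ref{level} therefore satisfy
\[
T_k\geq\int\log|(f_0)_{r_k}|\,w_k\,dm\geq\int\log|(G_k)_{r_k}|\,w_k\,dm>k\|w_k\|_\infty .
\]
If $g\in N(\D^2)$, then $\int\log^+|g_{r_k}|\,w_k\,dm=O(\|w_k\|_\infty)$. Since $\|w_k\|_\infty\geq1$, it follows that
\[
\int\log^+|g_{r_k}|\,w_k\,dm-T_k\to-\infty .
\]
By Lemma~\ref{level}, almost every level set of $F$ is a set of uniqueness for $N(\D^2)$.
\end{proof}

\begin{remark}
For every $a\in\C$, the means of $\log|f_1-af_0|$ over the tori $r\T^2$ are bounded from above, so the $a$-points of $F$ have a bounded counting function. In the ball, the Henkin--Skoda theorem would make each such divisor the zero divisor of a Nevanlinna function. Here, for almost every $a$, one cannot obtain such a zero divisor even by adding further zeros.
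\end{remark}

\end{document}
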